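\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathbf c}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}\ }

\title[Soliton resolution for the critical gKdV in the plane]{Soliton resolution at arbitrary mass for the critical gKdV equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mass critical Zakharov--Kuznetsov equation $u_t+\pa_1(\Delta u+u^3)=0$, the two dimensional form of the critical gKdV equation. We prove that every global solution bounded in $H^1$, of any mass, is outside the radiation cone a finite sum of decoupled solitary waves and of a remainder with small gradient, for all times except a set of upper Banach density zero. The main step is a Liouville theorem for large solutions and general nonlinearities: a statistically stationary $H^1$ solution which drifts out of the radiation cone is a solitary wave. No sign, symmetry, decay or spectral condition is assumed.
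\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
The generalized Korteweg--de Vries equation in the plane, or generalized Zakharov--Kuznetsov equation, is
\begin{equation}\label{gzk}
u_t+\pa_1(\Delta u+f(u))=0,\qquad x=(x_1,x_2)\in\R^2,
\end{equation}
for a real valued $u$. We always assume that, for some $p\ge2$,
\begin{equation}\label{F}
f\in C^1(\R),\qquad f(0)=0,\qquad |f'(u)|\le C(u^2+|u|^p),
\end{equation}
and we set $F(u)=\int_0^uf$. The mass and the energy are
$$M(u)=\int u^2,\qquad E(u)=\int e(u),\qquad e(u)=\tfrac12|\nabla u|^2-F(u).$$
A \emph{solitary wave} of speed $c>0$ is a solution $W(x_1-ct,x_2)$ with
\begin{equation}\label{sol}
\Delta W-cW+f(W)=0,\qquad W\in H^1\setminus\{0\}.
\end{equation}
The group velocities $-(3\xi_1^2+\xi_2^2,2\xi_1\xi_2)$ of linear waves fill the \emph{radiation cone}
$$\mathcal C=\{x:\ x_1+\sqrt3\,|x_2|\le0\}.$$

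Our main interest is the mass critical equation
\begin{equation}\label{zk}
u_t+\pa_1(\Delta u+u^3)=0,
\end{equation}
whose scaling $\lambda u(\lambda^3t,\lambda x)$ preserves $M$. It is locally well posed in $H^s$ for $s>3/4$ \cite{LP}. Its $H^1$ solutions conserve $M$ and $E$, and on compact time intervals they are limits in $C_tH^1$ of $H^2$ solutions. The Pohozaev identities and the sharp Gagliardo--Nirenberg inequality \cite{W} give, for all its solitary waves,
\begin{equation}\label{poh}
E(W)=0,\qquad cM(W)=\int|\nabla W|^2,\qquad M(W)\ge M(Q),
\end{equation}
where $Q$ is the positive ground state.

\subsection{The flow near the ground state}
In dimension one, the critical equation is $u_t+(u_{xx}+u^5)_x=0$. Its theory rests on the Liouville theorem of Martel and Merle \cite{MM1}: a solution which stays close to the soliton and does not disperse is a soliton. This led to the existence of blow up \cite{Me} and to the universality of the blow up profile \cite{MM2}. Martel, Merle and Rapha\"el then classified the flow near the soliton \cite{MMR1}, and showed that the unique minimal mass blow up solution governs the solutions which defocus \cite{MMR2}. They conjectured that this solution scatters. Zhang, Liu and Li \cite{ZLL} proved this, together with scattering below the ground state mass, and soliton resolution was obtained in \cite{SR} for masses at most slightly above that of the ground state.

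The results in the plane are of the same nature. C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} proved a Liouville theorem and asymptotic stability near the ground state for a range of subcritical powers. For \eqref{zk}, blow up near the ground state was proved by Farah, Holmer, Roudenko and Yang \cite{FHRY}, and the dynamics near $Q$ was studied by Chen, Lan and Yuan \cite{CLY}. These works use spectral properties of the linearization at $Q$.

\subsection{Large solutions}
All these theorems restrict the mass or the distance to the soliton. The question behind them is whether solitary waves are the only coherent structures at \emph{any} size. For the energy critical wave equation, a resolution into solitary waves along a sequence of times is known for all bounded solutions \cite{DJKM}. I know of no published result of this kind for a mass critical equation of KdV type. The missing piece is a Liouville theorem far from the ground state. In dimension one, it cannot hold for a general nonlinearity, since the modified KdV equation has breathers which travel to the right. We show that in the plane it does.

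\subsection{Statement of the results}
For $g\in L^2\setminus\{0\}$, we define the \emph{center} $X(g)\in\R^2$ by
$$\int\tanh\big(x_j-X_j(g)\big)\,g^2(x)\,dx=0,\qquad j=1,2.$$
We say that $g$ is centered if $X(g)=0$.

\begin{theorem}[Soliton resolution at arbitrary mass]\label{th1}
Let $u\in C([0,\infty);H^1)$ be a solution of \eqref{zk} with $\sup_t\|u(t)\|_{H^1}<\infty$. Let $\beta>0$, $0\le\gamma<\sqrt3$ and $\e>0$. Let $\mathcal G$ be the set of times $t$ for which there exist $J\ge0$, centered solitary waves $W_1,\dots,W_J$ of speeds $c_1,\dots,c_J$, and points $z_1,\dots,z_J$ such that
$$\sum_jM(W_j)\le M(u),\qquad \sqrt{c_j}\,|z_i-z_j|>\e^{-1}\quad(i\neq j),$$
\begin{equation}\label{res}
\int_{x_1+\gamma|x_2|>\beta t}\Big|\nabla\Big(u(t,x)-\sum_{j=1}^JW_j(x-z_j)\Big)\Big|^2dx<\e.
\end{equation}
Then
$$\lim_{T\to\infty}\ \inf_{t_0\ge0}\ \frac{|\mathcal G\cap[t_0,t_0+T]|}{T}=1.$$
If $E(u)=0$, the same holds with the integral in \eqref{res} taken over $\R^2$.
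\end{theorem}

By \eqref{poh}, $J\le M(u)/M(Q)$. The regions in \eqref{res} exhaust the complement of $\mathcal C$ as $\beta\to0$ and $\gamma\to\sqrt3$.

We now state the Liouville theorem. Fix $K>0$ and let $\mathcal X$ be the set of distributional solutions $U$ of \eqref{gzk} on $\R\times\R^2$ with $\sup_t\|U(t)\|_{H^1}\le K$. It is compact for the topology of $C_{\rm loc}(\R;L^2_{\rm loc})$, and its elements conserve the mass (Section~\ref{s21}). For $U\ne0$, we write $X(t)=X(U(t))$. On $\mathcal X_0=\{U\neq0:X(0)=0\}$, the flow modulo translations is
$$\sigma_tU=U(t+\cdot,X(t)+\cdot).$$
An \emph{ensemble} is a Borel probability measure $\PP$ on $\mathcal X_0$ which is invariant and ergodic under $\sigma_t$. Every ensemble has a \emph{mean velocity} $\bc\in\R^2$, such that $X(t)/t\to\bc$ almost surely (Lemma~\ref{vel}).

\begin{theorem}[Liouville theorem for large solutions]\label{th2}
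Assume \eqref{F}. Let $\PP$ be an ensemble with mean velocity $\bc\notin\mathcal C$. Then $\bc=(c,0)$ with $c>0$, and $\PP$-almost every $U$ is a solitary wave of speed $c$.
\end{theorem}

The uniform measure on a periodic orbit is an ensemble, so there is no breather outside the cone.

\begin{corollary}
Assume \eqref{F}. Let $U\in L^\infty(\R;H^1)$ be a nonzero solution of \eqref{gzk} with $U(t+T,x+x_0)=U(t,x)$, where $T>0$ and $x_0\notin\mathcal C$. Then $U$ is a solitary wave.
\end{corollary}

Let us say what is not proved. Theorem~\ref{th1} leaves out a small set of times, gives no information inside the cone when $E(u)>0$, and does not address unbounded solutions. It controls only the gradient of the remainder, which cannot detect a solitary wave that has become very flat. The one dimensional problem at arbitrary mass is not solved here: the proof uses the second space variable in an essential way.

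\medskip\noindent{\bf Notation.} Subscripts on solutions denote space derivatives. For $\zeta=\xi+i\kappa\in\C^2$, we set $\hat v(\zeta)=\int e^{-i\zeta\cdot z}v(z)\,dz$. For $\Omega\subset\R^2$, $T(\Omega)=\R^2+i\Omega$. We let $B=[0,1]^2$ and $\tau_{t,z}U=U(t+\cdot,z+\cdot)$. Constants may depend on $K$ and $f$.

\subsection{Strategy of the proof}\mbox{}

\step1 Exponential decay. Outside the cone, mass monotonicity gives some exponential decay in space, with constants which grow subexponentially in time. We use the method of \cite{MM1}, with the oblique weights of \cite{CMPS} and the symmetric variables of Gr\"unrock and Herr \cite{GH}.

\step2 Analytic continuation. Let $P$ be the dispersion relation in the moving frame. Since $f(u)$ decays faster than $u$, the Duhamel formula continues $\hat u$ to a larger tube, except where $P$ is real. The singularities form a union of components of the complex curves $\{P=\omega\}$, and a component which reaches $\R^2$ is not singular. We show that all the relevant curves reach $\R^2$, except one conic at $\omega=0$. In dimension one the sets $\{P=\omega\}$ are finite, and this step has no analogue. The use of the connectedness of a characteristic variety comes from Rellich type theorems in linear spectral theory; see H\"ormander \cite{H} and Kuchment and Vainberg \cite{KV}. The idea that radiation forbids periodic nonlinear waves appears in a perturbative setting in Sigal \cite{S}.

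\step3 Rigidity. The conic carries the tail of the solitary waves. By recurrence, this tail is independent of time. The difference of two time translates of $u$ therefore decays faster than every exponential. A Carleman estimate, in the spirit of \cite{KPV}, then shows that it vanishes.

\step4 Resolution. For \eqref{zk}, Theorem~\ref{th2} implies that an ensemble either consists of solitary waves, which have zero energy, or has positive energy and drifts into the cone. So no ensemble carries energy out of the cone. Time averages of a bounded solution decompose into ensembles. Hence no energy is left outside the cone, which forces the decomposition \eqref{res}.

\section{Conservation laws and localization}

\subsection{Local conservation laws}\label{s21}
An element $U$ of $\mathcal X$ is Lipschitz in time with values in $H^{-2}$, hence continuous with values in $L^2$. Set
$$\tilde F(U)=2Uf(U)-2F(U),\qquad j(U)=\big(\tilde F(U)-3U_1^2-U_2^2,\ -2U_1U_2\big).$$
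We mollify the equation and use $\pa_1f(U)\in L^{4/3}$ and $U\in L^4$. This gives, for $\phi\in W^{3,\infty}$,
\begin{equation}\label{mass}
\frac d{dt}\int\phi\,U^2=\int\nabla\phi\cdot j(U)+\int(\pa_1\Delta\phi)\,U^2.
\end{equation}
In particular the mass is conserved.

The next identity is the planar form of the energy flux identity used by Tao \cite{T}. For $\theta=(1,\theta_2)$ with $|\theta_2|<\sqrt3$, let $\pa_\theta=\theta\cdot\nabla$ and
$$k_\theta(U)=\frac12\sum_{i=1,2}\big(3U_{i1}^2+U_{i2}^2+2\theta_2U_{i1}U_{i2}\big)-3U^2\big(|\nabla U|^2+U_1\pa_\theta U\big)+\frac12U^6.$$
The first term is a positive definite quadratic form in $\nabla^2U$.

\begin{lemma}[Energy flux]\label{lemen}
Let $U\in L^\infty_tH^1\cap L^2_{t,\rm loc}H^2$ solve \eqref{zk} on an interval, with $\|U(t)\|_{H^1}\le K$. For $\varphi\in W^{3,\infty}(\R)$,
\begin{equation}\label{energy}
\Big|\frac d{dt}\int\varphi(\theta\cdot x)e(U)+\int\varphi'(\theta\cdot x)k_\theta(U)\Big|\le C\big(\|\varphi''\|_\infty+\|\varphi'''\|_\infty\big).
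\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\Delta U+U^3$. For smooth solutions, $\pa_te=\frac12\pa_1(Y^2)-\operatorname{div}(Y_1\nabla U)$, so that
$$\frac d{dt}\int\varphi\,e=-\int\varphi'\big(\tfrac12Y^2+Y\pa_\theta U_1\big)-\int\varphi''\,Y\pa_\theta U.$$
This formula extends to the stated class by mollification, because $U^3\in L^2_{t,\rm loc}H^1$. The quadratic parts of $\frac12Y^2+Y\pa_\theta U_1$ and of $k_\theta$ differ by a multiple of
$$\det\nabla^2U=\pa_{12}(U_1U_2)-\tfrac12\pa_{11}(U_2^2)-\tfrac12\pa_{22}(U_1^2).$$
Moreover, $\Delta U\,\pa_\theta U=\operatorname{div}(\nabla U\,\pa_\theta U)-\frac12\pa_\theta|\nabla U|^2$. We integrate by parts in these terms and in $\varphi'U^3(\Delta U+\pa_\theta U_1)$. The remainders are bounded by $C\int|\varphi'''||\nabla U|^2+C\int|\varphi''||U|^3|\nabla U|$.
\end{proof}

\subsection{Mean velocity}
Let $\PP$ be an ensemble. The mass is almost surely a constant $M>0$. We define
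\begin{equation}\label{defc}
\bc=\frac1M\,\EE\int j(U(0)).
\end{equation}

\begin{lemma}[Concentration along a ray]\label{vel}
Almost surely, for all $\delta>0$,
\begin{equation}\label{conc}
\int_{|x-\bc t|>\delta|t|}U^2(t)\to0\quad\text{and}\quad \frac{X(t)}t\to\bc\qquad\text{as }t\to\pm\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $b=j(U)-\bc U^2$. It is bounded in $L^1_x$, and $\EE\int b(0)=0$. For $\psi\in C_c^\infty(\R^2)$, \eqref{mass} gives
$$\Big[\int\psi\Big(\frac{x-\bc t}T\Big)U^2\Big]_{t=0}^{t=T}=\frac1T\int_0^T\!\!\int\nabla\psi\Big(\frac{x-\bc t}T\Big)\cdot b\,dx\,dt+O(T^{-2}).$$
Fix $S,R>0$. Up to an error $O(S/T)$, we may replace the inner integral at time $t$ by its average over $[t,t+S]$. In this average, we freeze $\nabla\psi$ at the point $(X(t)-\bc t)/T$. For $T\ge R$, the average is at most $C\Theta(\sigma_tU)$, where
$$\Theta(U)=\Big|\frac1S\int_0^S\!\!\int b\Big|+\frac1S\int_0^S\!\!\int\min\Big(1,\frac{|x|+S}R\Big)|b|.$$
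By Birkhoff's theorem, the upper limit of the absolute value of the bracket is at most $C\,\EE\Theta$. This tends to zero as $R\to\infty$ and then $S\to\infty$. Hence $\int\psi((x-\bc T)/T)U^2(T)\to\psi(0)M$ almost surely. A countable family of $\psi$ gives the first limit in \eqref{conc}, and the second follows from the definition of the center. Negative times are treated in the same way.
\end{proof}

\subsection{Symmetric variables and exponential decay}
Until the end of Section~\ref{s4}, $\PP$ is an ensemble with $\bc\notin\mathcal C$, and statements about $U$ hold almost surely. In the variables $4^{-1/3}(x_1\pm\sqrt3x_2)$, the operator $\pa_1\Delta$ becomes $\pa_1^3+\pa_2^3$, the derivative $\pa_1$ becomes $4^{-1/3}(\pa_1+\pa_2)$, and $\mathcal C$ becomes the closed negative quadrant. We absorb $4^{-1/3}$ in $f$ and write $(a,b)$ for the mean velocity in these variables. After exchanging the variables if necessary,
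$$a>0,\qquad b\le a.$$
The case $a=b$ is that of a velocity $\bc=(c,0)$ with $c>0$. The function $u(t,z)=U(t,z+t(a,b))$ solves
\begin{equation}\label{equ}
u_t+(\pa_1^3-a\pa_1)u+(\pa_2^3-b\pa_2)u+(\pa_1+\pa_2)f(u)=0.
\end{equation}
Replacing $U$ by $\sigma_\tau U$ replaces $u$ by
\begin{equation}\label{cov}
u(t+\tau,z+d(\tau)),\qquad\text{where } d(\tau)=X(\tau)-\tau(a,b)=o(|\tau|).
\end{equation}
The reflection $U(t,x)\mapsto U(-t,-x)$ maps $\PP$ to an ensemble with the same velocity. We use it to change the sign of exponential weights.

We call a function of time \emph{tempered} if it is $O(e^{\e|t|})$ for every $\e>0$. For a function $v(t,z)$, let $\Omega(v)$ be the interior of the set of $\kappa\in\R^2$ such that $\|e^{\kappa\cdot z}v(t)\|_{L^2}$ is tempered. This set is convex. The bounds are uniform for $\kappa$ in compact subsets of $\Omega(v)$, and hold there in $L^1$ as well.

\begin{lemma}[Exponential decay]\label{dec}
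We have $0\in\Omega(u)$.
\end{lemma}

\begin{proof}
Consider the nonempty open set of $\kappa\in(0,\infty)^2$ such that
$$\kappa_1^3+\kappa_2^3<\mu:=\tfrac14(a\kappa_1+b\kappa_2).$$
Let $\phi(r)=e^r/(1+e^r)$, so that $|\phi'''|\le\phi'\le e^r$. Fix $t$ and $R$, and evaluate $\phi$ at $\kappa\cdot z+\mu(s-t)-R$ for $s\le t$. In the present variables, \eqref{mass} gives
$$\frac d{ds}\int\phi\,u^2\le\int\phi'\big(-3\kappa_1u_1^2-3\kappa_2u_2^2-2\mu u^2+(\kappa_1+\kappa_2)\tilde F(u)\big).$$
On a unit square $B'$, the function $\phi'$ varies by a bounded factor, and
$$\int_{B'}|\tilde F(u)|\le C\|u\|_{L^2(B')}\|u\|^2_{H^1(B')}.$$
So the squares on which $\|u(s)\|_{L^2(B')}$ is small enough give a nonpositive contribution. By \eqref{conc}, the other squares lie in a disc $|z|\le r(s)$, where $r$ is locally bounded and $r(s)=o(|s|)$. Therefore
$$\frac d{ds}\int\phi\,u^2\le Ce^{|\kappa|r(s)+\mu(s-t)-R}.$$
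By \eqref{conc} again, $\int\phi u^2\to0$ as $s\to-\infty$. We integrate, multiply by $e^R$ and let $R\to\infty$:
$$\int e^{\kappa\cdot z}u^2(t)\le C\int_{-\infty}^te^{|\kappa|r(s)-\mu(t-s)}\,ds.$$
The right-hand side is tempered. Thus $\Omega(u)$ contains a nonempty open set, and by reflection it contains the opposite set. Convexity concludes the proof.
\end{proof}

\section{Analytic continuation of the Fourier transform}\label{s3}

\subsection{Regular points}
In this subsection, $v$ is either $u$, or $u(\cdot+t_*)-u$ for a fixed $t_*\in\R$. In both cases $\Omega(v)\supset\Omega(u)$, and
\begin{equation}\label{eqv}
\pa_t\hat v=iP\hat v-i(\zeta_1+\zeta_2)\hat g,\qquad g=Vv,
\end{equation}
where
$$P(\zeta)=q_a(\zeta_1)+q_b(\zeta_2),\qquad q_c(w)=w^3+cw,$$
\begin{equation}\label{bV}
|V|\le C(\bar u^2+\bar u^p),\qquad\bar u=|u|+|u(\cdot+t_*)|.
\end{equation}
We shall often use that, for real $\xi$ and $\kappa$,
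\begin{equation}\label{q}
\im q_c(\xi+i\kappa)=\kappa(3\xi^2+c-\kappa^2),\qquad\re q_c'(\xi+i\kappa)=3\xi^2+c-3\kappa^2.
\end{equation}

Let $\Omega^+=\Omega(v)+\Omega(u)$. For $\kappa\in\Omega(u)$, interpolation with the $H^1$ bound shows that $e^{\kappa\cdot z}\bar u$ is tempered in some $L^q$ with $q>2$. By \eqref{bV} and H\"older's inequality, $e^{\kappa\cdot z}g$ is then tempered in $L^1\cap L^r$ for some $r\in(1,2)$, uniformly for $\kappa$ in a given compact subset of $\Omega^+$. For $\zeta\in T(\Omega^+)$ with $\pm\im P(\zeta)>0$, we may therefore define the holomorphic function
\begin{equation}\label{defh}
h(t,\zeta)=-i(\zeta_1+\zeta_2)\int_{\mp\infty}^te^{i(t-s)P(\zeta)}\hat g(s,\zeta)\,ds.
\end{equation}
It coincides with $\hat v$ on $T(\Omega(v))$, because $\hat v(t,\zeta)$ is tempered there.

We call a point of $T(\Omega^+)$ \emph{regular} if $h(0,\cdot)$ extends holomorphically near it. The extension is unique, since $\{\im P\ne0\}$ is dense. We have
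\begin{equation}\label{evol}
h(t)=e^{itP}h(0)-i(\zeta_1+\zeta_2)\int_0^te^{i(t-s)P}\hat g(s)\,ds,
\end{equation}
so every $h(t,\cdot)$ extends near a regular point. All points of $T(\Omega(v))$ are regular, and in particular all real points.

A path in $T(\Omega^+)$ is \emph{admissible} if, along it, $P$ is a real constant and $\nabla P\ne0$.

\begin{lemma}[Propagation along level curves]\label{prop}
If one point of an admissible path is regular, then all its points are regular.
\end{lemma}

\begin{proof}
Regularity is an open condition, so we only need to show that it is closed along the path. Near a point of the path, choose holomorphic coordinates $(\omega,w)$ in a bidisc $D\times D$ centered at this point, where $\omega$ is $P$ minus its value on the path. Then $h=h(0,\cdot)$ is holomorphic on $(D\setminus\R)\times D$.

Suppose that $(0,w_0)$ is regular, with $|w_0|<\rho:=\operatorname{dist}(w_0,\pa D)$. Write $h=\sum h_k(\omega)(w-w_0)^k$. On a small disc around $\omega=0$, the functions $k^{-1}\log|h_k|$ are subharmonic and uniformly bounded above. For $\omega\notin\R$, hence almost everywhere, their upper limit is at most $-\log\rho$. As in Hartogs' lemma, the submean value inequality on discs and Fatou's lemma show that this bound holds locally uniformly for all small $\omega$. The series therefore converges near $(0,0)$, which is regular.
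\end{proof}

\begin{lemma}[Regularity implies decay]\label{pw}
Let $\Omega'\subset\Omega^+\cap(0,\infty)^2$ be open and convex, and suppose that it meets $\Omega(v)$. If all points of $T(\Omega')$ are regular, then $\Omega'\subset\Omega(v)$.
\end{lemma}

\begin{proof}
Let $\kappa$ vary in a compact subset of $\Omega'$. By \eqref{q}, there is $R$ such that $\im P(\xi+i\kappa)\ge c_0(1+|\xi|^2)$ for $|\xi|\ge R$. By \eqref{defh} and the Hausdorff--Young inequality,
$$\|h(t,\cdot+i\kappa)\|_{L^2(|\xi|\ge R)}\le C\int_0^\infty s^{-1/r}e^{-c_0s}\|e^{\kappa\cdot z}g(t-s)\|_{L^r}\,ds,$$
which is tempered. Now let $|\xi|\le R$ and $\e>0$. Where $|\im P|\ge2\e$, \eqref{defh} gives $|h(t)|\le C_\e e^{\e|t|}$. Where $|\im P|\le2\e$, we use \eqref{evol} and the fact that $h(0)$ is bounded on compact subsets of $T(\Omega')$, and we get $|h(t)|\le C_\e e^{3\e|t|}$.

Thus $h(t)$ is holomorphic in $T(\Omega')$, with tempered $L^2$ bounds on the slices, and it equals $\hat v(t)$ in a smaller tube. We conclude by the Paley--Wiener theorem for tubes \cite[Ch.~III]{SW}.
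\end{proof}

\subsection{A family of admissible paths}
Let $\kappa_a=\sqrt{a/3}$ and $\mathcal S=\{|\im w|\le\kappa_a\}$. By \eqref{q}, $\re q_a'>0$ on $\mathcal S\setminus\{\pm i\kappa_a\}$. Hence $q_a$ is a homeomorphism from $\mathcal S$ onto the closed region between the two curves
$$q_a(\xi\pm i\kappa_a)=\xi^3\pm i\kappa_a\big(3\xi^2+\tfrac23a\big),\qquad\xi\in\R.$$
We denote its inverse by $q_a^{-1}$.

Assume in this subsection that $b>0$, and let
$$\mathcal D=\big\{|\kappa_1|/\sqrt a+|\kappa_2|/\sqrt b<1\big\}.$$
On the tube over the rectangle $(0,\sqrt a)\times(0,\sqrt b)$, we have $\im P>0$. We apply Lemma~\ref{pw}, with $v=u$, to the intersection of this rectangle with $\Omega^+$. Since $\Omega^+$ contains the closure of $\Omega(u)$, the set $\Omega(u)$ is relatively closed in the rectangle, and so contains it. By reflection and convexity, $\mathcal D\subset\Omega(u)$. Therefore $2\mathcal D\subset\Omega^+$ for both choices of $v$.

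For $0\le\lambda\le\sqrt b$, we have $|q_b(i\lambda)|=\lambda(b-\lambda^2)\le\frac23b\sqrt{b/3}\le\frac23a\kappa_a$. So for $\omega\in\R$ we may define
\begin{equation}\label{Xi}
\Xi_\omega(\lambda)=\big(q_a^{-1}(\omega-q_b(i\lambda)),\ i\lambda\big).
\end{equation}
This point depends continuously on $(\omega,\lambda)$. It lies in $T(2\mathcal D)$, because $1/\sqrt3+1<2$. It satisfies $P=\omega$, and $\Xi_\omega(0)$ is real. Finally, $\pa_1P\neq0$ at $\Xi_\omega(\lambda)$, with one exception: $a=b$, $\omega=0$ and $\lambda=\kappa_a$. The exceptional point is
$$\zeta_*=(-i\kappa_a,i\kappa_a).$$
By Lemma~\ref{prop}, \emph{the path $\Xi_\omega$ consists of regular points, unless $a=b$ and $\omega=0$.}

\subsection{The tail is stationary}

\begin{lemma}[Regularity at the exceptional point]\label{node}
Let $a=b$ and $v=u(\cdot+t_*)-u$. Then $\zeta_*$ is regular for $v$.
\end{lemma}

\begin{proof}
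In this proof, $h$ is the function \eqref{defh} associated with $u$. The one associated with $v$ is $h(t+t_*)-h(t)$.

\step1 The singularities near $\zeta_*$. Set $s=\zeta_1+\zeta_2$ and $\eta=\zeta_2-\zeta_1$, so that
$$P=s\chi,\qquad\chi=a+\tfrac14s^2+\tfrac34\eta^2.$$
The point $\zeta_*$ is $(s,\eta)=(0,2i\kappa_a)$, and $(s,\chi)$ are local coordinates there. In a small bidisc in these coordinates, the sets $\{s\chi=\omega\}$ with $\omega\ne0$ are annuli. For small real $\omega\neq0$, such an annulus contains the regular point $\Xi_\omega(\kappa_a)$. The punctured disc $\{s=0,\chi\ne0\}$ contains the points $\Xi_0(\lambda)=(-i\lambda,i\lambda)$ for $\lambda$ slightly smaller than $\kappa_a$, and these are joined to the origin by an admissible path. By Lemma~\ref{prop}, $h$ is holomorphic outside $\{\chi=0\}$ in a neighborhood of $\zeta_*$ which depends only on $a$.

Fix a small circle $\Gamma\subset\{\im\eta\ge\kappa_a\}$ around $2i\kappa_a$. Fix $s_0>0$ so small that, for $|s|\le s_0$, $\chi$ has one zero $\eta(s)$ inside $\Gamma$ and none on $\Gamma$. For $y\in\R$, define
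\begin{equation}\label{defG}
G(t,s,y)=\oint_\Gamma e^{i\eta y}h(t,s,\eta)\,d\eta=\oint_\Gamma e^{i\eta y+its\chi}h(0,s,\eta)\,d\eta.
\end{equation}
The second equality follows from \eqref{evol}. We claim that $G$ does not depend on $t$, and we may assume that $G\not\equiv0$.

Write $G=\sum_ks^kG_k(t,y)$. By \eqref{defG}, $\pa_tG=is(a+\frac14s^2-\frac34\pa_y^2)G$. Hence each $G_k$ is a polynomial in $t$, and the first nonzero one, say $G_\ell$, is a function of $y$ only. It is real analytic.

\step2 The transverse position is tight. By \eqref{cov}, the function associated with $\sigma_nU$ is
\begin{equation}\label{covG}
G^n(t,s,y)=e^{is\,d_\parallel(n)}G\big(t+n,s,y+d_\perp(n)\big),
\end{equation}
where $d_\parallel=\frac12(d_1+d_2)$ and $d_\perp=\frac12(d_2-d_1)$. In particular $G^n_\ell(y)=G_\ell(y+d_\perp(n))$, and $\ell$ is invariant.

The supremum of $|h(0)|$ on $\{|s|\le s_0\}\times\Gamma$ is finite, and $\max_{|y|\le1}|G_\ell|$ is positive. Both are measurable functions of $U$. By Poincar\'e recurrence, there are a constant $A$ and an infinite set $\mathcal I$ of integers $n\ge0$, containing $0$, such that for $n\in\mathcal I$ and $|s|\le s_0$,
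\begin{equation}\label{rec}
|G^n(0,s,y)|\le A\max_{\eta\in\Gamma}e^{-y\im\eta},\qquad\max_{|y|\le1}|G^n_\ell(y)|\ge\frac1A.
\end{equation}
By Cauchy's formula, $|G_\ell^n(y)|\le Ce^{-\kappa_ay}$ for $y\ge0$ and $n\in\mathcal I$.

If $d_\perp(n)\to+\infty$ along a subsequence of $\mathcal I$, then $G_\ell^n=G_\ell(\cdot+d_\perp(n))\to0$ on $[-1,1]$, which contradicts \eqref{rec}. If $d_\perp(n)\to-\infty$, then $G_\ell(y)=G_\ell^n(y-d_\perp(n))\to0$ for every $y$, which is also absurd. So $d_\perp$ is bounded on $\mathcal I$.

\step3 Conclusion. Fix $y$ and consider the function
$$G(t,s,y)\,\overline{G(t,\bar s,y)},$$
which is holomorphic in $s$. The factor $e^{isd_\parallel}$ of \eqref{covG} cancels in this product. By \eqref{rec} and step 2, the product is bounded for $t\in\mathcal I$ and $|s|\le s_0$. Its Taylor coefficients in $s$ are polynomials in $t$, so they are constant. Thus, for real $s$, $|G(t,s,y)|$ does not depend on $t\in\R$.

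In \eqref{defG}, we can shrink $\Gamma$ to the point $\eta(s)$, where $\chi=0$. So $t\mapsto G(t,s,y)$ is an entire function of exponential type zero. It is bounded on $\R$, hence constant by the Phragm\'en--Lindel\"of theorem. This holds for real $s$, and therefore for all $s$, which proves the claim.

Differentiating $G(t_*,s,y)-G(0,s,y)=0$ at $y=0$, we find that $\oint_\Gamma\eta^k(h(t_*)-h(0))\,d\eta=0$ for all $k\ge0$. So $h(t_*)-h(0)$ coincides with its Cauchy integral over $\Gamma$, which is holomorphic near $\zeta_*$.
\end{proof}

\subsection{Decay faster than every exponential}
From now on, we fix $t_*$ and set
\begin{equation}\label{defv}
v=u\quad\text{if }a\ne b,\qquad v=u(\cdot+t_*)-u\quad\text{if }a=b.
\end{equation}

\begin{proposition}\label{super}
We have $\Omega(v)=\R^2$.
\end{proposition}

\begin{proof}
Fix $0<\delta<\kappa_a$ such that $[-2\delta,2\delta]^2\subset\Omega(u)$.

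\step1 The second variable. We claim that $(0,\delta)\times(0,\infty)\subset\Omega(v)$. Suppose that $(0,\delta)\times(0,\rho)\subset\Omega(v)$, which is true for $\rho=\delta$. Then $[0,\delta]\times[0,\rho+\delta]\subset\Omega^+$. By Lemma~\ref{pw} and induction, it is enough to prove that a point $\zeta=\xi+i\kappa$ is regular whenever
$$0<\kappa_1<\delta,\qquad0<\kappa_2<\rho+\delta,\qquad\omega:=P(\zeta)\in\R.$$
By \eqref{q}, $\im q_a(\zeta_1)>0$, and so $\im q_b(\zeta_2)<0$. We join $\zeta$ to a regular point by an admissible path in three pieces. Along the first two, $\zeta_1$ stays in the interior of $\mathcal S$, so that $\pa_1P\ne0$.

First, we move $q_a(\zeta_1)$ down and $q_b(\zeta_2)$ up, vertically and at unit speed, until both are real:
$$\dot\zeta_1=-i/q_a'(\zeta_1),\qquad\dot\zeta_2=i/q_b'(\zeta_2).$$
As long as $\im q_b(\zeta_2)<0$, we have $\kappa_2>0$ and $\kappa_2^2>3\xi_2^2+b$, so that $\re q_b'(\zeta_2)<0$. Also $\re q_a'(\zeta_1)>0$. Therefore both $\kappa_1$ and $\kappa_2$ decrease, and the path stays in $T(\Omega^+)$. At its end, $\zeta_1$ is real. If $\zeta_2$ is real too, we are done. Otherwise $\kappa_2^2=3\xi_2^2+b$.

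Second, we move $\zeta_2$ along this hyperbola by decreasing $|\xi_2|$. Then $q_b(\zeta_2)$ stays real, $\kappa_2$ decreases, and $\zeta_1=q_a^{-1}(\omega-q_b(\zeta_2))$ is real. If $b\le0$, we reach a real point and we are done. If $b>0$, we reach $\Xi_\omega(\sqrt b)$.

Third, we follow $\Xi_\omega$, which consists of regular points unless $a=b$ and $\omega=0$. In that case, Lemma~\ref{node} shows that $\Xi_0(\lambda)$ is regular for $\lambda$ slightly larger than $\kappa_a$, and $\Xi_0$ is admissible on $[\lambda,\sqrt a]$. This proves the claim.

\step2 The first variable. By reflection, $(-\delta,0)\times(-\infty,0)\subset\Omega(v)$. The open convex set $\Omega(v)$ is thus a strip $(A_-,A_+)\times\R$, with $A_-<0<A_+$. Suppose that $A_+<\infty$. Then $\Omega^+$ contains $[0,A_++\delta]\times\R$.

Let $0<\kappa_1<A_++\delta$, $\omega=P(\zeta)\in\R$ and $\nabla P(\zeta)\neq0$. Move $\zeta_1$ to the real axis inside $\{0\le\im\zeta_1\le\kappa_1\}$, avoiding the critical points of $q_a$ except perhaps at the start. Let $\zeta_2$ follow as a continuous root of $q_b(\zeta_2)=\omega-q_a(\zeta_1)$. This path is admissible and ends in $T(\Omega(v))$, so $\zeta$ is regular.

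The critical points of $P$ are finite in number, and isolated singularities are removable in $\C^2$. Lemma~\ref{pw} now gives $(0,A_++\delta)\times(0,\infty)\subset\Omega(v)$, a contradiction. So $A_+=\infty$, and $A_-=-\infty$ by reflection.
\end{proof}

\section{Proof of the Liouville theorem}\label{s4}

\subsection{A Carleman estimate}
The position of the solution is known only up to $o(t)$, so we need norms which are invariant under translations at each time. Let
$$Z=L^{20}+L^3,\qquad Z'=L^{20/19}\cap L^{3/2}.$$
By \eqref{bV}, $V(t)$ is bounded in $L^s$ for each $s\in[1,\infty)$. Hence multiplication by $V(t)$ is bounded from $Z$ to $Z'$, uniformly in $t$.

Let $\kappa=(\rho,\rho)$. For $\pm t>0$ and $l=0,1$, let $\mathcal T_l(t)$ be the Fourier multiplier with symbol
$$\pm(\zeta_1+\zeta_2)^l\,e^{itP(\zeta)}\,\mathbf 1_{\{\pm\im P(\zeta)>0\}},\qquad\zeta=\xi+i\kappa.$$

\begin{lemma}\label{carl}
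For $\rho$ large and $l=0,1$, the norm $\|\mathcal T_l(t)\|_{Z'\to Z}$ tends to zero as $|t|\to\infty$, and
$$\int_\R\|\mathcal T_l(t)\|_{Z'\to Z}\,dt\le C\rho^{-1/5}.$$
\end{lemma}

The proof is given in Appendix~\ref{app}.

\subsection{Conclusion}
Let $v$ be given by \eqref{defv}, let $\rho$ be large, and set $w=e^{\kappa\cdot z}v$. By Proposition~\ref{super} and interpolation with the $H^1$ bound, $w$ is locally bounded in time with values in $L^1\cap L^3\subset Z\cap Z'$.

\step1 Recurrence. We claim that
\begin{equation}\label{liminf}
\liminf_{t\to\pm\infty}\|w(t)\|_{Z'}<\infty.
\end{equation}
We use Kesten's theorem \cite{K}: if $S_n$ is the sum of the first $n$ terms of a real stationary sequence, then $\liminf S_n/n>0$ almost surely on the event $\{S_n\to+\infty\}$. No integrability is required.

Let $N(U)=\|w(0)\|_{Z'}$. By \eqref{cov}, $\|w(n)\|_{Z'}=e^{\kappa\cdot d(n)}N(\sigma_nU)$. The sequence
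$$S_n=\kappa\cdot d(n)+\log(1+N(\sigma_nU))-\log(1+N(U))$$
has stationary increments, and $S_n/n\to0$ in probability. So $S_n$ almost surely does not tend to $+\infty$. The same argument applies as $n\to-\infty$, and \eqref{liminf} follows.

\step2 Vanishing of $v$. For $t_-<t<t_+$, we integrate \eqref{eqv} forward from $t_-$ where $\im P>0$, and backward from $t_+$ where $\im P<0$:
$$w(t)=\mathcal T_0(t-t_-)w(t_-)-\mathcal T_0(t-t_+)w(t_+)-i\int_{t_-}^{t_+}\mathcal T_1(t-s)(Vw)(s)\,ds.$$
For $\rho$ large, Lemma~\ref{carl} shows that the last term defines an operator of norm at most $\frac12$ on $L^1((t_-,t_+);Z)$. Hence
$$\int_{t_-}^{t_+}\|w\|_Z\,dt\le C\big(\|w(t_-)\|_{Z'}+\|w(t_+)\|_{Z'}\big).$$
Let $t_\pm\to\pm\infty$ along sequences given by \eqref{liminf}. We first get $w\in L^1(\R;Z)$. For fixed $t$, the two boundary terms tend to zero, so that $w=-i\,\mathcal T_1*(Vw)$ on $\R$. Thus $\|w\|_{L^1Z}\le\frac12\|w\|_{L^1Z}$, and $v=0$.

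\step3 If $a\ne b$, we have obtained $u=0$, which is impossible. So $a=b$. Taking all rational $t_*$, we find that $u$ does not depend on $t$. In the original variables, $U=W(x_1-ct,x_2)$ and $\pa_1(\Delta W-cW+f(W))=0$. The bracket belongs to $H^{-1}$, so it vanishes. Theorem~\ref{th2} is proved.\qed

\section{Resolution of bounded solutions}

In this section $f(u)=u^3$, and we return to the original variables. Let $\mathcal W\subset\mathcal X$ be the set of solitary wave solutions. By \eqref{poh}, their speeds are bounded, and \eqref{sol} has no nonzero $H^1$ solution for $c=0$. Hence $\mathcal W\cup\{0\}$ is closed.

\subsection{Energy of an ensemble}

\begin{lemma}[Sign of the energy and of its flux]\label{sign}
Let $\PP$ be an ensemble and $\bar E=\EE\,E(U(0))$.

{\rm (i)} We have $\bar E\ge0$, with equality if and only if $\PP(\mathcal W)=1$.

{\rm (ii)} If $\EE\|U(0)\|_{H^2}^2<\infty$, then $\EE\int k_\theta(U(0))\ge0$ for all $|\theta_2|<\sqrt3$.
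\end{lemma}

\begin{proof}
(i) Since $\tilde F=\frac32U^4$, the first component of \eqref{defc} reads
$$c_1M=2\,\EE\int U_2^2(0)-6\bar E.$$
If $\bar E\le0$, then $c_1>0$, and Theorem~\ref{th2} gives $\PP(\mathcal W)=1$. Conversely, $\PP(\mathcal W)=1$ implies $\bar E=0$ by \eqref{poh}.

(ii) By stationarity, Lemma~\ref{lemen} applies almost surely. Let $\varphi\in W^{3,\infty}$ with $\varphi(r)=r$ for $|r|\le|\theta\cdot\bc|+1$. Then
$$\EE\Big[\int\varphi\Big(\frac{\theta\cdot x}T\Big)e(U)\Big]_{t=0}^{t=T}=-\frac1T\int_0^T\EE\int\varphi'\Big(\frac{\theta\cdot x}T\Big)k_\theta(U)\,dx\,dt+O(T^{-1}).$$
We recenter each integral at $X(t)$. The law of $\sigma_tU$ does not depend on $t$, the functions $e$ and $k_\theta$ are integrable for $d\PP\,dx$, and $X(t)/t\to\bc$. Letting $T\to\infty$, we obtain
$$\EE\int k_\theta(U(0))=-(\theta\cdot\bc)\,\bar E.$$
If $\theta\cdot\bc\le0$, this is nonnegative by (i). If $\theta\cdot\bc>0$, then $\bc\notin\mathcal C$, and $\bar E=0$ by Theorem~\ref{th2}.
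\end{proof}

\subsection{Time averages of a bounded solution}
Let $u$ be as in Theorem~\ref{th1}, with $\|u(t)\|_{H^1}\le K$. We set $u(t)=u(0)$ for $t<0$. Let $\mathcal Y$ be the set of functions of $t\in\R$ which are bounded by $K$ in $H^1$ and Lipschitz in $H^{-2}$, with the constant given by the equation. It is compact in $C_{\rm loc}(\R;L^2_{\rm loc})$ and contains $\mathcal X$ and all the $\tau_{t,z}u$. On $\mathcal Y$, define
$$\mathcal N(U)=\int_0^1\|U\|^2_{H^1(B)}dt,\qquad\varpi(U)=\sup_{0\le t\le1}\|U\|^2_{L^4(B)},$$
$$\mathcal E(U)=\int_0^1\!\!\int_Be(U),\qquad\mathcal K_\theta(U)=\int_0^1\!\!\int_Bk_\theta(U),$$
with $\mathcal K_\theta=+\infty$ if $U\notin L^2((0,1);H^2(B))$. The function $\varpi$ is continuous. From $\|\nabla U\|_{L^4(B)}^2\le C\|\nabla U\|_{L^2(B)}\|\nabla U\|_{H^1(B)}$, we get
\begin{equation}\label{low}
\mathcal E\ge-C\varpi\mathcal N,\qquad\mathcal K_\theta\ge c_\theta\|\nabla^2U\|^2_{L^2((0,1)\times B)}-C\varpi\mathcal N.
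\end{equation}
The functionals $\mathcal N$, $\mathcal E$ and $\mathcal K_\theta$ are lower semicontinuous. For $\mathcal K_\theta$, note that along a convergent sequence on which it is bounded, the gradients converge in $L^2((0,1);L^4(B))$, by \eqref{low} and interpolation.

Let $I_n\subset[0,\infty)$ be intervals with $|I_n|\to\infty$. Let $\chi_n(z)$ be weights with $0\le\chi_n\le C$ and $\|\nabla\chi_n\|_\infty\to0$. Define measures $m_n$ on $\mathcal Y$ by
$$\int\Phi\,dm_n=\frac1{|I_n|}\int_{I_n}\int_{\R^2}\chi_n(z)\,\Phi(\tau_{t,z}u)\,dz\,dt.$$
They satisfy $\int\mathcal N\,dm_n\le C$. The next lemma is a form of the classical construction of Palm measures.

\begin{lemma}[Decomposition into ensembles]\label{palm}
Along a subsequence, $m_n$ converges vaguely on $\mathcal Y\setminus\{0\}$ to a Radon measure $m$. There is a measure $\Lambda$ on the set of ensembles such that, for all Borel $\Phi\ge0$,
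\begin{equation}\label{disint}
\int\Phi\,dm=\int\EE_\PP\Big[\int_{\R^2}\Phi(\tau_{0,z}U)\,dz\Big]\,d\Lambda(\PP).
\end{equation}
For $\Phi=\mathcal E$ and $\Phi=\mathcal K_\theta$, the formula \eqref{disint} holds as well, and
\begin{equation}\label{fatou}
\int\Phi\,dm\le\liminf_n\int\Phi\,dm_n.
\end{equation}
\end{lemma}

\begin{proof}
Every $U\ne0$ has a neighborhood on which $\|U(t_0)\|_{L^2(|x|<R)}>\delta$ for some $t_0,R,\delta$. By Chebyshev's inequality, $\int|\Phi(\tau_{t,z}u)|\,dz$ is therefore bounded in $t$ for each $\Phi\in C_c(\mathcal Y\setminus\{0\})$. This gives a vague limit $m$. Since $|I_n|\to\infty$ and $\nabla\chi_n\to0$, it is invariant under all the $\tau_{t,z}$ and carried by $\mathcal X$. Moreover $\int\mathcal N\,dm<\infty$.

Let $\pi U\in\mathcal X_0$ be the centered translate of $U$, and set
$$\nu(A)=m\{U:\ \pi U\in A,\ X(0)\in B\}.$$
We insert $1=\int\mathbf 1_B(X(0)-z)\,dz$ in $\int\Phi\,dm$ and use the invariance in space. This gives $\int\Phi\,dm=\iint\Phi(\tau_{0,z}U)\,dz\,d\nu$. In particular, for $\Psi\ge0$ on $\mathcal X_0$,
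$$\int\Psi M\,d\nu=\int\Psi(\pi U)\,\|U(0)\|^2_{L^2(B)}\,dm.$$
By the invariance of $m$ in time and mass conservation, $M\,d\nu$ is a finite measure invariant under $\sigma_t$. Its ergodic decomposition yields \eqref{disint}. The negative parts of $\mathcal E$ and $\mathcal K_\theta$ are integrable by \eqref{low}, so \eqref{disint} extends to them.

For \eqref{fatou}, take $\psi\in C_c(\mathcal Y\setminus\{0\})$ with $0\le\psi\le1$ and $\psi=1$ on the compact set $\{\varpi\ge\delta\}$. By \eqref{low}, $\int(1-\psi)\Phi\,dm_n\ge-C\delta$. By lower semicontinuity, $\liminf\int\psi\Phi\,dm_n\ge\int\psi\Phi\,dm$. We let $\psi\uparrow1$ and $\delta\to0$.
\end{proof}

Lemma~\ref{sign} and \eqref{disint} imply that
\begin{equation}\label{signs}
\int\mathcal K_\theta\,dm\ge0,\qquad\int\mathcal E\,dm\ge0,
\end{equation}
and that $m$ is carried by $\mathcal W$ if $\int\mathcal E\,dm=0$. Indeed, by \eqref{low}, an ensemble with $\EE\|U(0)\|^2_{H^2}=\infty$ contributes $+\infty$ to the first integral.

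\subsection{No energy is left outside the cone}
Fix a smooth nondecreasing $\varphi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$\mathcal E_{\theta,L}(t)=\int\varphi(\theta\cdot z/L)\,\mathcal E(\tau_{t,z}u)\,dz.$$

\begin{proposition}\label{noenergy}
Let $|\theta_2|<\sqrt3$, $T_n\to\infty$ and $T_n/L_n\to\lambda\in(0,\infty)$. Then $\limsup_n\mathcal E_{\theta,L_n}(T_n)\le0$.
\end{proposition}

\begin{proof}
We apply \eqref{energy} with the weight $\int_B\varphi(\theta\cdot(x-z)/L)\,dz$, which is a function of $\theta\cdot x$. We integrate on $[s,T+s]$ and average over $s\in[0,1]$. This gives, for $L\ge1$,
$$\mathcal E_{\theta,L}(T)-\mathcal E_{\theta,L}(0)+\frac1L\int_0^T\!\!\int\varphi'(\theta\cdot z/L)\,\mathcal K_\theta(\tau_{t,z}u)\,dz\,dt\le\frac{CT}{L^2}.$$
The inequality holds first for $H^2$ solutions. It then holds for $u$ by approximation in $C_tH^1$, using \eqref{low} and Fatou's lemma.

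As $L\to\infty$, $\mathcal E_{\theta,L}(0)\to0$. With $I_n=[0,T_n]$ and $\chi_n=\varphi'(\theta\cdot z/L_n)$, we obtain
$$\mathcal E_{\theta,L_n}(T_n)\le-\frac{T_n}{L_n}\int\mathcal K_\theta\,dm_n+o(1).$$
We conclude by applying \eqref{fatou} and \eqref{signs} along a subsequence which realizes the upper limit.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
The set $\mathcal G$ is open in $[0,\infty)$. If the conclusion fails, there are arbitrarily long intervals in which its complement has proportion at least $2\delta>0$. We cut such an interval, of length $T$, into pieces of length about $\sqrt T$ and discard the first ones. This produces intervals $I_n=[t_n,t_n+T_n]$ with $T_n\to\infty$, $T_n\le t_n$ and
\begin{equation}\label{bad}
|I_n\setminus\mathcal G|\ge\delta T_n.
\end{equation}
Let $\theta^\pm=(1,\pm\gamma)$ and $L_n=\beta t_n/3$, and set
$$\chi_n(z)=\varphi(\theta^+\!\cdot z/L_n)+\varphi(\theta^-\!\cdot z/L_n),\qquad\tilde\chi_n=\chi_n*\mathbf 1_B,$$
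$$g_n(t)=\int\tilde\chi_n\,e(u(t)).$$
For $n$ large and $t\in I_n$, we have $\tilde\chi_n\ge1$ on the region of \eqref{res}. Proposition~\ref{noenergy} gives
\begin{equation}\label{mean}
\frac1{T_n}\int_{I_n}g_n\,dt=\int\mathcal E\,dm_n+O(T_n^{-1})\le o(1).
\end{equation}
For the last statement of the theorem, we take $\chi_n=1$ instead, and \eqref{mean} follows from $E(u)=0$.

\step1 At most times, all the profiles are solitary waves. We pass to the subsequence of Lemma~\ref{palm}. By \eqref{mean}, \eqref{fatou} and \eqref{signs}, the measure $m$ is carried by $\mathcal W$.

Let $\mathcal Q$ be a compact subset of $\mathcal Y\setminus(\mathcal W\cup\{0\})$. The set $\mathcal Q'=\{\tau_{0,z}U:U\in\mathcal Q,\ |z|\le1\}$ has the same property, so $m_n(\mathcal Q')\to0$. Consequently, for each $\delta'>0$, the times $t\in I_n$ at which $\tau_{t,z}u\in\mathcal Q$ for some $z$ with $\chi_n(z)\ge\delta'$ form a set of measure $o(T_n)$.

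By exhaustion and a diagonal argument, there are sets $I_n'\subset I_n$ with $|I_n'|/T_n\to1$ and the following property. If $s_n\in I_n'$ and $\chi_n(z_n)$ is bounded away from zero along a subsequence, then all limit points of $\tau_{s_n,z_n}u$ along this subsequence belong to $\mathcal W\cup\{0\}$.

\step2 Decomposition. Let $s_n\in I_n'$. We pass to subsequences freely and start with $r_n=u(s_n)$. As long as there are points $z_n$ with $\lim\chi_n(z_n)>0$ such that $r_n(\cdot+z_n)$ has a nonzero weak limit, we subtract the translate of this limit from $r_n$. Each new sequence of points diverges from the previous ones. The new profile is therefore a weak limit of translates of $u(s_n)$, and it is a solitary wave by step 1. We may take it centered. The masses decouple, so by \eqref{poh} the process stops after finitely many steps. We obtain
$$u(s_n)=\sum_{j=1}^JW_j(\cdot-z_n^j)+r_n,\qquad\sum_jM(W_j)\le M(u),$$
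where $|z_n^i-z_n^j|\to\infty$ for $i\ne j$, $r_n(\cdot+z_n^j)\rightharpoonup0$ in $H^1$, and
$$\sup_z\ \chi_n(z)\,\|r_n\|^2_{L^4(z+B)}\to0.$$
Summing over unit squares, we get $\int\tilde\chi_nr_n^4\to0$. Since $\tilde\chi_n$ varies slowly and $E(W_j)=0$,
\begin{equation}\label{pyth}
g_n(s_n)=\frac12\int\tilde\chi_n|\nabla r_n|^2+o(1).
\end{equation}

\step3 Conclusion. The sequence $s_n\in I_n'$ was arbitrary, so \eqref{pyth} gives $\inf_{I_n'}g_n\ge-o(1)$. The functions $g_n$ are uniformly bounded, and \eqref{mean} then shows that $T_n^{-1}\int_{I_n}|g_n|\to0$. By \eqref{bad}, we can choose $s_n\in I_n'\setminus\mathcal G$ with $g_n(s_n)\to0$. For this choice, \eqref{pyth} gives $\int\tilde\chi_n|\nabla r_n|^2\to0$ along a subsequence. Hence $s_n\in\mathcal G$ for some large $n$, a contradiction. Theorem~\ref{th1} is proved.\qed

\appendix
\section{Proof of Lemma \ref{carl}}\label{app}

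We write $\zeta=\rho(\xi+i(1,1))$ and $P=\rho^3P_\rho(\xi)$, and we use polar coordinates $(R,\alpha)$ for $\xi$. For $\rho$ large,
$$\im P_\rho=3(R^2-R_0^2)\quad\text{with }\tfrac34\le R_0\le1,\qquad\re P_\rho=\xi_1^3+\xi_2^3+\text{a linear form}.$$
Consider the multipliers with symbols
$$(\xi_1+\xi_2+2i)^l\,e^{itP_\rho}\,\mathbf 1_{\{t\im P_\rho>0\}}.$$
We split them according to $R\le2$ or $R>2$. All constants below are independent of $\rho$.

\step1 An oscillatory integral. Let $\Phi$ be a real trigonometric polynomial of degree three whose third harmonic has amplitude $A\ge1$. We claim that
\begin{equation}\label{vdc}
\Big|\int_0^{2\pi}e^{i\Phi(\alpha)}\psi(\alpha)\,d\alpha\Big|\le CA^{-1/8}\|\psi\|_{C^1}.
\end{equation}
Indeed, $|\Phi'(\alpha)|=\frac32A\prod_{j=1}^6|e^{i\alpha}-w_j|$ for some $w_j\in\C$. H\"older's inequality gives $\int|\Phi'|^{-1/7}\le CA^{-1/7}$. So the set $\{|\Phi'|\le A^{1/8}\}$ has measure at most $CA^{-1/8}$. Its complement consists of a bounded number of arcs on which $\Phi'$ is monotone, and one integration by parts on these arcs proves \eqref{vdc}.

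\step2 The region $R\le2$. On the circle of radius $R$, the phase $t\re P_\rho+z\cdot\xi$ is a trigonometric polynomial of degree three. Its third harmonic has amplitude $\frac{\sqrt2}4|t|R^3$, whatever $z$. For $|t|$ large, \eqref{vdc} bounds the convolution kernel by
$$C|t|^{-1/8}\int_{1/2}^2e^{-c|t||R-R_0|}\,dR+Ce^{-c|t|}\le C|t|^{-9/8}.$$
For the other $t$, the kernel is bounded. The operator is also bounded on $L^2$. By interpolation, its norm from $L^{20/19}$ to $L^{20}$ is at most $C(1+|t|)^{-81/80}$.

\step3 The region $R>2$. Here $t>0$, and the $L^3$ norm of the symbol is at most $Ct^{-5/6}e^{-ct}$. By the Hausdorff--Young inequality, this bounds the norm of the operator from $L^{3/2}$ to $L^3$.

\medskip
Both bounds are integrable in $t$ and tend to zero at infinity. When we undo the scaling, the time integral of the norm from $L^{q'}$ to $L^q$ is multiplied by $\rho^{\,l-3+2(1-2/q)}$. For $l\le1$ and $q\in\{3,20\}$, this factor is at most $\rho^{-1/5}$.\qed

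\end{document}
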